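\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Fourier series on compact abelian groups]{Norm and pointwise convergence of Fourier series on compact abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characters of every compact metrizable abelian group can be arranged in a sequence for which the maximal partial sum operator is bounded on $L^p$ for all $1<p<\infty$, with a bound depending only on $p$. In particular, the characters of the infinite-dimensional torus, suitably ordered, form a Schauder basis for $L^p(\T^\infty)$. As part of the proof, we establish the Carleson--Hunt theorem for Vilenkin systems of unbounded type. Finally, we show that summation over convex sets never gives norm convergence in all of $L^p(\T^\infty)$ when $p\neq 2$.
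\end{abstract}

\maketitle

\section{Introduction}

The Fourier series of a function on a compact abelian group comes with no preferred order of summation. We ask whether there is always an order for which the two basic convergence theorems on the circle $\T$ remain true, namely M.~Riesz's theorem on convergence in $L^p$ and the theorem of Carleson and Hunt \cite{Ca,Hu} on convergence almost everywhere. For $p=2$, the second question is Kolmogorov's rearrangement problem (see \cite{Bo}) in the case of systems of characters.

The difficulty with norm convergence is visible on $\T^\infty$. One needs at least $n+1$ linear inequalities to cut out a bounded region in $\RR^n$, and each of them normally costs a constant factor in $L^p$. Konyagin, Queff\'elec, Saksman, and Seip \cite{KQSS} made the role of these inequalities explicit. By adjoining one new variable for each linear form, they turned the partial sum operator of an arbitrary polytope into the Riesz projection of a larger torus. They then let the polytope approximate a ball and concluded that Riesz projection does not map $L^\infty(\T^\infty)$ into $L^p(\T^\infty)$ for any $p>2$.

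Our arguments resemble that of \cite{KQSS} in adjoining variables, but we do so mainly to obtain upper bounds. Our main result, stated in Section~\ref{sec:order}, is that both convergence theorems hold on every compact metrizable abelian group for a suitable order of summation. In that section we construct the order and prove norm convergence. The partial sums are taken over finite sets which, after a lifting, act on each difference of a martingale as an initial segment of a lexicographic order.

Section~\ref{sec:max} contains the maximal inequality that completes the proof. For totally disconnected groups, this inequality concerns the usual order of the Vilenkin system, and it requires no bound on the orders of the generators. In Section~\ref{sec:convex}, we use the argument of \cite{KQSS} to show that cubes, balls, and all other convex sets fail on $\T^\infty$.

\subsection*{Notation}
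We always assume that $1<p<\infty$ and put $p':=p/(p-1)$. The relation $A\ll B$ means that $A\le CB$ with $C$ depending only on $p$, and $A\asymp B$ means that $A\ll B\ll A$. In particular, implied constants never depend on the group. The spectrum of a function is the support of its Fourier transform.

\section{Ordering the characters of a compact abelian group}\label{sec:order}

Let $G$ be an infinite compact metrizable abelian group with normalized Haar measure $\PP$, and let $\Gamma$ be its countable dual group. We write both groups additively and denote by $\chi_\gamma$ the character corresponding to $\gamma$ in $\Gamma$. For $E\subset\Gamma$ and a trigonometric polynomial $f$, we set
\[ S_Ef:=\sum_{\gamma\in E}\hat f(\gamma)\chi_\gamma . \]

Three classes of earlier results are relevant. On $\T^n$, summation over dilates of a polytope gives convergence in norm and almost everywhere (see \cite{Fe}), but with constants that grow with $n$; rectangular sums on $\T^\infty$ were studied by Rubio de Francia \cite{RdF}. For totally disconnected groups, norm convergence was proved by Young \cite{Y}, Schipp \cite{Sc}, and Simon \cite{Si}. We return to pointwise convergence on these groups in Section~\ref{sec:max}. Finally, the Hardy space $H^p(\T^\infty)$ behaves well, because a single linear inequality cuts out a finite part of the positive cone. In the order given by the Bohr lift, the monomials form a basis for this space by Helson's theorem (see \cite[Ch.~8]{Ru} and \cite{AOS}), and the analogue of Carleson's theorem is due to Hedenmalm and Saksman \cite{HS}. Ma, Lu, and Zu \cite{MLZ} recently showed that $H^p(\T^\infty)$ has an unconditional basis only when $p=2$.

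None of these results applies to $L^p(\T^\infty)$ itself. As far as we know, it has been open whether any ordering of the characters is a basis for this space when $p\ne2$. We prove the following.

\begin{theorem}\label{thm:main}
There is an enumeration $\gamma_1,\gamma_2,\dots$ of $\Gamma$ such that
\[ \Big\|\sup_{N\ge1}\Big|\sum_{j=1}^N\hat f(\gamma_j)\chi_{\gamma_j}\Big|\,\Big\|_p\le C_p\|f\|_p \]
for all $1<p<\infty$ and all $f$ in $L^p(G)$. The constant $C_p$ depends only on $p$.
\end{theorem}

Since the trigonometric polynomials are dense, we get both convergence theorems.

\begin{corollary}
In this order, the Fourier series of every $f$ in $L^p(G)$, $1<p<\infty$, converges to $f$ in norm and almost everywhere.
\end{corollary}

A closed translation invariant subspace is spanned by the characters it contains, and so we also have:

\begin{corollary}
Every closed translation invariant subspace of $L^p(G)$, $1<p<\infty$, has a Schauder basis consisting of characters, with basis constant at most $C_p$.
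\end{corollary}

The plan is to start from a well-ordering of $\Gamma$ whose initial segments are good Fourier multipliers. These segments are in general infinite. We obtain finite sets by piecing together many of them with smooth cutoffs, chosen so that no piece meets the region where its cutoff passes from $1$ to $0$.

We will use Doob's maximal inequalities and two further known results. The first consists of the inequalities of Burkholder and Rosenthal.

\begin{theorem}\label{thm:burk}
Let $d_0,\dots,d_n$ be the differences of a martingale with values in a Hilbert space, $d_0$ being its initial value. Then
\begin{equation}\label{eq:burk}
\Big\|\sum_k d_k\Big\|_p\asymp\Big\|\Big(\sum_k|d_k|^2\Big)^{1/2}\Big\|_p .
\end{equation}
If $p\ge2$, $d_0=0$, and $\E_k$ denotes the $k$th conditional expectation, then also
\begin{equation}\label{eq:ros}
\Big\|\sum_k d_k\Big\|_p\asymp\Big\|\Big(\sum_k\E_{k-1}|d_k|^2\Big)^{1/2}\Big\|_p+\Big(\sum_k\|d_k\|_p^p\Big)^{1/p}.
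\end{equation}
\end{theorem}

See \cite[Thms.~2.10 and 2.12]{HH} for the scalar case. The vector-valued form of \eqref{eq:burk} follows by the Khinchin--Kahane inequality. That of \eqref{eq:ros} then follows from the scalar statements for the differences $\pm|d_k|$ with independent signs.

The second result is the vector-valued Carleson--Hunt theorem. For an integer $m\ge2$, let $\K_m$ be the group of $m$th roots of unity and $D_m:=\{0,\dots,m-1\}$. We also set $\K_\infty:=\T$ and $D_\infty:=\Z$. For a function $h$ on $\K_m$, define
\[ \mathcal Ch(\eta):=\sup_I\Big|\sum_{a\in I}\hat h(a)\eta^a\Big|, \]
where $I$ runs over the finite intervals in $D_m$.

\begin{theorem}\label{thm:CH}
For $1<q,r<\infty$ and $2\le m\le\infty$,
\[ \Big\|\Big(\sum_i(\mathcal Ch_i)^r\Big)^{1/r}\Big\|_{L^q(\K_m)}\le C(q,r)\Big\|\Big(\sum_i|h_i|^r\Big)^{1/r}\Big\|_{L^q(\K_m)} . \]
\end{theorem}

For $m=\infty$, see \cite{RRT}. One passes to finite $m$ by Marcinkiewicz's sampling argument \cite[Ch.~X, \S7]{Z}, which we recall. Each $h_i$ is the restriction of a polynomial with exponents in $D_m$. Such a polynomial, with coefficients in any normed space, is reproduced by the de la Vall\'ee Poussin kernel. Hence its norm in $L^q(\K_m)$ is at most an absolute constant times its norm in $L^q(\T)$. We apply this to the $\ell^r(\ell^\infty)$-valued polynomial formed by all the partial sums. For $\ell^r$-valued polynomials, the reverse inequality follows by duality from the case $m=\infty$, because the inner products on $\K_m$ and $\T$ agree on polynomials with exponents in $D_m$.

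\subsection{A well-ordering of $\Gamma$}

Choose a finite or infinite list of generators $e_1,e_2,\dots$ of $\Gamma$ such that the subgroups $\Gamma_k:=\Z e_1+\dots+\Z e_k$ increase strictly, starting from $\Gamma_0:=\{0\}$. Let $m_k\le\infty$ be the order of $\Gamma_k/\Gamma_{k-1}$. Every element of $\Gamma$ is in a unique way a finite sum $\sum a_ke_k$ with digits $a_k$ in $D_{m_k}$. A coset of $\Gamma_k$ is obtained by prescribing all digits beyond the $k$th.

We give $D_m$ its natural order when $m$ is finite, and we order $D_\infty$ as $0\prec1\prec-1\prec2\prec-2\prec\cdots$. Two elements of $\Gamma$ are compared at the last digit where they differ. The resulting order $\prec$ has least element $0$, and it is a well-ordering. Indeed, a nonincreasing sequence stays in some $\Gamma_n$; its $n$th digit is eventually constant, then so is its $(n-1)$th digit, and so on. We set
\[ W(\beta):=\{\gamma\in\Gamma:\ \gamma\preceq\beta\}. \]
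If $\beta$ has digits $b_k$, then
\begin{equation}\label{eq:W}
W(\beta)-\beta=\{0\}\cup\bigcup_{k\ge1}\bigcup_{a\in I_k}(ae_k+\Gamma_{k-1}),
\end{equation}
where $I_k$ is the set $\{a-b_k:a\prec b_k\}$, shifted by $m_k$ when $m_k$ is finite. In either case, $I_k$ is a finite interval in $D_{m_k}$, possibly empty, that does not contain $0$.

Let $G_k\subset G$ be the annihilator of $\Gamma_k$, and let $\F_k$ be the $\sigma$-algebra of $G_k$-invariant Borel sets. The corresponding conditional expectation is
\[ \E_kf(x)=\int_{G_k}f(x+y)\,dy=S_{\Gamma_k}f(x). \]
A coset $v$ of $\Gamma_k$ splits into cosets $c$ of $\Gamma_{k-1}$, which are distinguished by their $k$th digit $a(c)$. For $y$ in $G_{k-1}$, we have
\begin{equation}\label{eq:lift}
S_cf(x+y)=\omega_v(y)\,\eta^{a(c)}S_cf(x),\qquad \eta:=\chi_{e_k}(y),
\end{equation}
where $\omega_v$ is unimodular, does not depend on $c$, and equals $1$ when $v=\Gamma_k$. As $y$ runs over $G_{k-1}$, the variable $\eta$ is uniformly distributed on $\K_{m_k}$. Thus \eqref{eq:lift} makes the $k$th digit the exponent of a new variable, as is done with linear forms in \cite[Lem.~2.5]{KQSS}, and $\E_{k-1}$ becomes integration in that variable.

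The proof of our first lemma follows Schipp's approach to norm convergence \cite{Sc}.

\begin{lemma}\label{lem:seg}
For finitely many $\beta_i$ in $\Gamma$ and trigonometric polynomials $f_i$, we have
\[ \Big\|\Big(\sum_i|S_{W(\beta_i)}f_i|^2\Big)^{1/2}\Big\|_p\ll\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p . \]
\end{lemma}

\begin{proof}
By duality, we may assume that $p\ge2$. Put $h_i:=\overline{\chi_{\beta_i}}f_i$ and $h_i':=S_{W(\beta_i)-\beta_i}h_i$, so that $|h_i'|=|S_{W(\beta_i)}f_i|$. Let $d_k$ and $d_k'$ be the martingale differences of the $\ell^2$-valued functions $(h_i)$ and $(h_i')$ with respect to $(\F_k)$. Then $d_0'=d_0$. For $k\ge1$ and fixed $x$, each coordinate of $d_k(x+y)$ is a polynomial in $\eta$ by \eqref{eq:lift}. By \eqref{eq:W}, the corresponding coordinate of $d_k'(x+y)$ is its partial sum over an interval. Parseval's identity and Theorem~\ref{thm:CH} therefore give
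\[ \E_{k-1}|d_k'|^2\le\E_{k-1}|d_k|^2\quad\text{and}\quad\|d_k'\|_p\ll\|d_k\|_p , \]
and the lemma follows from \eqref{eq:ros}.
\end{proof}

In particular, each $S_{W(\beta)}$ extends to a bounded operator on $L^p(G)$.

\subsection{From infinite to finite sets}

Given probability measures $\mu_1,\dots,\mu_J$ on $G$, we define
\begin{equation}\label{eq:Phi}
\Phi_0:=0,\qquad \Phi_j:=\prod_{l=j}^J|\hat\mu_l|^2,\quad 1\le j\le J,
\end{equation}
and let $T_j$ be the Fourier multiplier operator with symbol $\Phi_j$. These will be our smooth cutoffs. Adjoining one variable for each measure turns them into conditional expectations. This is a case of Rota's dilation theorem (see \cite[Ch.~IV]{St}). We combine it with the familiar principle that operators satisfying a square function estimate may be applied separately to the terms of an unconditional decomposition \cite{CPSW}.

\begin{lemma}\label{lem:glue}
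If each of the sets $A_{ij}$ is empty or of the form $W(\beta)$, then
\begin{equation}\label{eq:glue}
\Big\|\Big(\sum_i\Big|\sum_{j=1}^JS_{A_{ij}}(T_j-T_{j-1})f_i\Big|^2\Big)^{1/2}\Big\|_p\ll\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p .
\end{equation}
Moreover, if $0=j_0<j_1<\dots<j_K\le J$, then
\begin{equation}\label{eq:LP}
\big\|\max_j|T_jf|\big\|_p+\Big\|\Big(\sum_{k=1}^K|T_{j_k}f-T_{j_{k-1}}f|^2\Big)^{1/2}\Big\|_p\ll\|f\|_p .
\end{equation}
\end{lemma}

\begin{proof}
We equip $G^{J+1}$ with the measure $\PP\times\mu$, where $\mu:=\mu_1\times\dots\times\mu_J$. The function $f(x+y_1+\dots+y_J)$ has the same distribution as $f$, also when $f$ is vector-valued. Let $M_jf$ be its conditional expectation given $x,y_1,\dots,y_{j-1}$, and set $M_0f:=0$ and $\Delta_j:=M_j-M_{j-1}$. The operator
\[ QH(x):=\int H(x-y_1-\dots-y_J,y_1,\dots,y_J)\,d\mu(y) \]
is a positive contraction from $L^p(G^{J+1})$ to $L^p(G)$, and it remains a contraction on $\ell^2$-valued functions. Since
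\[ M_j\chi_\gamma=\chi_\gamma(x+y_1+\dots+y_{j-1})\prod_{l=j}^J\overline{\hat\mu_l(\gamma)}, \]
we have $QM_j=T_j$. Hence \eqref{eq:LP} follows from Doob's inequality and \eqref{eq:burk}.

The same formula shows that $\Delta_jS_A=S_A\Delta_j$, where $S_A$ acts in the variable $x$. In particular, the vectors $(S_{A_{ij}}\Delta_jf_i)_i$, $1\le j\le J$, are the differences of a martingale. Using in turn the contractivity of $Q$, \eqref{eq:burk}, Lemma~\ref{lem:seg} for fixed $y$, and \eqref{eq:burk} again, we bound the left-hand side of \eqref{eq:glue} by
\begin{align*}
\Big\|\Big(\sum_i\Big|\sum_jS_{A_{ij}}\Delta_jf_i\Big|^2\Big)^{1/2}\Big\|_p
&\ll\Big\|\Big(\sum_{i,j}|S_{A_{ij}}\Delta_jf_i|^2\Big)^{1/2}\Big\|_p\\
&\ll\Big\|\Big(\sum_{i,j}|\Delta_jf_i|^2\Big)^{1/2}\Big\|_p
\ll\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p .\qedhere
\end{align*}
\end{proof}

We now come to the main construction. We descend through $\Gamma$ in a finite set that is enlarged at every step. As with Goodstein's sequences \cite{Gd}, it is the well-ordering that forces the descent to end.

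\begin{lemma}\label{lem:sets}
There are finite sets $\emptyset=E_0\subset E_1\subset E_2\subset\cdots$ with union $\Gamma$ such that
\[ \big\|\sup_k|S_{E_k}f|\big\|_p+\Big\|\Big(\sum_{k\ge1}|S_{E_k\setminus E_{k-1}}f|^2\Big)^{1/2}\Big\|_p\ll\|f\|_p \]
for all $1<p<\infty$ and all trigonometric polynomials $f$.
\end{lemma}

\begin{proof}
Fix finite sets $\Lambda_j$ increasing to $\Gamma$, and start from $\beta_1:=0$ and $F_0:=\emptyset$. Given $\beta_1,\dots,\beta_j$, we choose a probability measure $\mu_j$ with finite spectrum such that
\begin{equation}\label{eq:fejer}
\sum_{i=1}^j\big(1-|\hat\mu_j(\beta_i)|^2\big)\le2^{-j}.
\end{equation}
For instance, we may write the group generated by $\beta_1,\dots,\beta_j$ as $\Z^d\times H$ with $H$ finite, let $V$ be a large cube times $H$, and use the density $|V|^{-1}|\sum_{\gamma\in V}\chi_\gamma|^2$. We set
\[ F_j:=F_{j-1}\cup\Lambda_j\cup\supp\hat\mu_j , \]
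which is a finite set containing $0$ and $\beta_1,\dots,\beta_j$. If $\beta_j\ne0$, then we let $\beta_{j+1}$ be the immediate predecessor of $\beta_j$ in $F_j$. If $\beta_j=0$, then we let $\beta_{j+1}$ be the largest element of $F_j$.

Since $\prec$ is a well-ordering, $\beta_j=0$ for infinitely many indices $1=j_1<j_2<\cdots$. We put $j_0:=0$ and
\[ E_k:=\{\beta_j:\ j_{k-1}<j\le j_k\}. \]
The descent that forms $E_{k+1}$ starts at the largest element of $F_{j_k}$ and cannot skip any element of this set. Hence
\begin{equation}\label{eq:nest}
E_k\subset F_{j_k}\subset E_{k+1},
\end{equation}
and the sets $E_k$ increase to $\Gamma$.

Fix $K$, and define $\Phi_j$ and $T_j$ by \eqref{eq:Phi} with $J:=j_K$. We claim that
\begin{equation}\label{eq:vec}
\Big\|\Big(\sum_{k=1}^K|S_{E_k}f_k|^2\Big)^{1/2}\Big\|_p\ll\Big\|\Big(\sum_{k=1}^K|f_k|^2\Big)^{1/2}\Big\|_p .
\end{equation}
For a given $k$, write $a:=j_{k-1}+1$ and $b:=j_k$. Set $A_{kj}:=W(\beta_{\max(j,a)})$ for $j\le b$ and $A_{kj}:=\emptyset$ for $j>b$. Summation by parts gives
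\[ \psi_k:=\sum_{j=1}^J\one_{A_{kj}}(\Phi_j-\Phi_{j-1})=\sum_{j=a}^b\Phi_j\one_{A_{kj}\setminus A_{k,j+1}} . \]
The function $\Phi_j$ vanishes outside $F_j$, and by construction $\beta_j$ is the only element of $F_j$ in $A_{kj}\setminus A_{k,j+1}$. Therefore
\[ \psi_k=\sum_{j=a}^b\Phi_j(\beta_j)\one_{\{\beta_j\}}, \]
and by \eqref{eq:fejer},
\[ \sum_{\gamma\in\Gamma}|\one_{E_k}(\gamma)-\psi_k(\gamma)|\le\sum_{j=a}^b\sum_{l=j}^J\big(1-|\hat\mu_l(\beta_j)|^2\big)\le1 . \]
Replacing $\one_{E_k}$ by $\psi_k$ thus changes $S_{E_k}f_k$ by at most $\|f_k\|_1$ at each point. By Minkowski's inequality, $(\sum\|f_k\|_1^2)^{1/2}$ does not exceed the right-hand side of \eqref{eq:vec}. Hence \eqref{eq:vec} follows from \eqref{eq:glue}.

Now suppose that the spectrum of $f$ lies in $E_K$. By \eqref{eq:nest}, $\Phi_{j_{k-1}}$ vanishes outside $E_k$, and so for $1\le k\le K$,
\[ S_{E_k}f-T_{j_{k-1}}f=S_{E_k}(T_{j_k}f-T_{j_{k-1}}f)+S_{E_k}(f-T_{j_k}f). \]
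By \eqref{eq:fejer}, the last term is bounded pointwise by $\sum_{l\ge j_k}2^{-l}\|f\|_1\le2^{1-k}\|f\|_1$. Thus \eqref{eq:vec} and \eqref{eq:LP} yield
\[ \Big\|\Big(\sum_{k=1}^K|S_{E_k}f-T_{j_{k-1}}f|^2\Big)^{1/2}\Big\|_p\ll\|f\|_p . \]
The lemma follows from this, the triangle inequality, and \eqref{eq:LP}.
\end{proof}

The enumeration in Theorem~\ref{thm:main} is obtained by listing $E_1$, then $E_2\setminus E_1$, then $E_3\setminus E_2$, and so on, each block in the order $\prec$. Every partial sum then has the form
\begin{equation}\label{eq:partial}
S_{E_{k-1}}f+S_{W(\beta)}S_{E_k\setminus E_{k-1}}f .
\end{equation}
By Lemmas~\ref{lem:seg} and~\ref{lem:sets}, the partial sum operators are uniformly bounded on $L^p(G)$. We have therefore already proved that the characters form a Schauder basis in this order.

\section{The maximal operator and Vilenkin systems of unbounded type}\label{sec:max}

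To handle the second term in \eqref{eq:partial}, we need to estimate
\[ W^*f:=\sup_{\beta\in\Gamma}|S_{W(\beta)}f| . \]
When all $m_k$ are finite, $\prec$ is the usual order of the Vilenkin system, and $W^*$ is its Carleson operator. Its boundedness was proved by Billard \cite{Bi} and Sj\"olin \cite{Sj} for the Walsh system and by Gosselin \cite{Go} when $\sup m_k<\infty$. For unbounded $(m_k)$, G\'at \cite{Ga} proved that the Fej\'er means of a function in $L^p$ converge almost everywhere. The corresponding problem for the partial sums has to our knowledge remained open.

\begin{theorem}\label{thm:max}
For every $G$ and every choice of the generators $e_k$, we have $\|W^*f\|_p\ll\|f\|_p$.
\end{theorem}

\begin{corollary}
The Vilenkin--Fourier series of a function in $L^p$, $p>1$, converges almost everywhere, whether or not the sequence $(m_k)$ is bounded.
\end{corollary}

Let us first see how the main theorem follows. We once more adjoin variables, this time one for each block.

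\begin{proof}[Proof of Theorem~\ref{thm:main}]
By density and monotone convergence, it suffices to consider a trigonometric polynomial $f$. Choose $K$ and $n$ such that its spectrum lies in $E_K\cap\Gamma_n$, and put $u_k:=S_{E_k\setminus E_{k-1}}f$. Consider
\[ u(x,\zeta):=\sum_{k=1}^K\zeta_ku_k(x) \]
on $G\times\T^K$. As generators of $\Gamma\times\Z^K$ we take $e_1,\dots,e_n$, then the unit vectors of $\Z^K$, and then the remaining $e_k$. In the resulting order, $\zeta_kS_{W(\beta)}u_k$ is a sum of consecutive terms of $u$, so that $\max_kW^*u_k(x)\le2W^*u(x,\zeta)$. Theorem~\ref{thm:max} and Khinchin's inequality give
\[ \big\|\max_kW^*u_k\big\|_p\ll\|u\|_p\ll\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_p . \]
We conclude by \eqref{eq:partial} and Lemma~\ref{lem:sets}.
\end{proof}

Our proof of Theorem~\ref{thm:max} uses Schipp's method of tree martingales (see \cite{SW}). One counts the minimal vertices of a tree at which a given threshold is exceeded, and then one estimates a martingale starting from each of them. When the $m_k$ are unbounded, these martingales may have large jumps. The additional ingredient is Lemma~\ref{lem:gain}, which shows that the jumps are summable to a fixed power over the whole tree, once the largest term has been removed from each of them.

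\subsection{Removing the largest term}

We fix $p$ and set
\[ r:=2\max(p,p'),\qquad
\Psi(t):=\begin{cases}t^r,&0\le t\le1,\\ 1+\frac rp(t^p-1),&t\ge1.\end{cases} \]
Both $\Psi(t)$ and $\Psi(t^{1/p})$ are convex and increasing, and
\begin{equation}\label{eq:Psi}
\min(t^r,t^p)\le\Psi(t)\le\frac rp\min(t^r,t^p).
\end{equation}
We will need the following form of uniform convexity. Let $\|\cdot\|$ be the norm of $\ell^r$, and set $L_u(z):=r\sum_i|u_i|^{r-2}\Real(\overline{u_i}z_i)$. Then
\begin{equation}\label{eq:conv}
\Psi(\|u+z\|)-\Psi(\|u\|)-L_u(z)\gg\Psi(\|z\|)\qquad\text{when }\|u\|\le1/2 .
\end{equation}
For $\|z\|\le1/2$, this follows by summing the standard inequality
\[ |a+b|^r-|a|^r-r|a|^{r-2}\Real(\overline ab)\gg|b|^r, \]
which holds since $r\ge2$. The left-hand side of \eqref{eq:conv} is convex in $z$ and vanishes at $0$, so it is $\gg1$ for all $\|z\|\ge1/2$. For large $\|z\|$, it is at least $(\|z\|-1)^p-1-r\|z\|\gg\|z\|^p$. This proves \eqref{eq:conv}.

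Let $f\neq0$ be a trigonometric polynomial with spectrum in $\Gamma_n$, $n\ge1$. The cosets of $\Gamma_k$ that meet the spectrum will be called the vertices of level $k$, $0\le k\le n$. Under inclusion, they form a finite tree with root $\Gamma_n$ and with leaves at level $0$. We write $f_v:=S_vf$ and note that $|f_v|$ is $\F_k$-measurable when $v$ has level $k$.

Suppose $v$ has level $k\ge1$. Let $c_v=c_v(x)$ be the first child $c$ of $v$ for which $|f_c(x)|$ is maximal. This choice is $\F_{k-1}$-measurable. We define the $\F_k$-measurable functions
\[ \delta_v:=|f_v-f_{c_v}|,\qquad \delta_v^*:=\max_I\Big|\sum_{c\ne c_v,\ a(c)\in I}f_c\Big|, \]
where $c$ runs over the children of $v$ and $I$ over the finite intervals in $D_{m_k}$. Let $U_k$, $V_k$, and $V_k^*$ be the $\ell^r$ norms of the respective families $(f_v)$, $(\delta_v)$, and $(\delta^*_v)$, with $v$ running over level $k$. Finally, we set
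\[ \Omega_k:=\big\{\max_{l<k}\E_l|f|^p\le2^{-p}\big\}\in\F_{k-1},\qquad 1\le k\le n+1 . \]

\begin{lemma}\label{lem:gain}
The function
\[ Z:=\sum_{k=1}^n\one_{\Omega_k}\Big(\E_{k-1}\Psi(V_k)+\min\big(1,(V_k^*)^r\big)\Big) \]
satisfies $\E Z\ll\|f\|_p^p$.
\end{lemma}

\begin{proof}
Let $H_k$ be the $\ell^r$ norm of $(f_{c_v})$, with $v$ running over level $k$. We use Minkowski's inequality and then, by means of \eqref{eq:lift}, the Hausdorff--Young inequality on $\K_{m_k}$ with exponent $\min(p,2)$. This gives
\begin{equation}\label{eq:HY}
(\E_{k-1}U_k^p)^{r/p}\ge\sum_v(\E_{k-1}|f_v|^p)^{r/p}\ge\sum_v\Big(\sum_{c}|f_c|^{r/2}\Big)^2\ge H_k^r+3(U_{k-1}^r-H_k^r).
\end{equation}
In the last step, we expanded the square and used that $|f_{c_v}|\ge|f_c|$. Since $H_k\le U_{k-1}$, we see that $(U_k^p)$ is a submartingale. Its last term is $|f|^p$.

On $\Omega_k$, we therefore have $H_k\le U_{k-1}\le(\E_{k-1}U_k^p)^{1/p}\le1/2$, and by Jensen's inequality the left-hand side of \eqref{eq:HY} is at most $\E_{k-1}\Psi(U_k)$. Rearranging, we find that on $\Omega_k$,
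\[ \E_{k-1}\Psi(U_k)-\Psi(U_{k-1})\ge\frac23\big(\E_{k-1}\Psi(U_k)-\Psi(H_k)\big). \]
For fixed $x$ in $\Omega_k$, we apply \eqref{eq:conv} to
\[ u:=\big(f_{c_v}(x)\big)_v,\qquad z:=\Big(\sum_{c\ne c_v}f_c(x)\eta^{a(c)-a(c_v)}\Big)_v . \]
By \eqref{eq:lift}, $\|u+z\|=U_k(x+y)$ and $\|z\|=V_k(x+y)$. Since $z$ has mean zero in $\eta$, integration gives
\[ \E_{k-1}\Psi(V_k)\ll\E_{k-1}\Psi(U_k)-\Psi(U_{k-1})\qquad\text{on }\Omega_k . \]
The sets $\Omega_k$ decrease, and $\kappa:=\sum_{k=1}^n\one_{\Omega_k}$ is a stopping time. Summing over $k$ and using \eqref{eq:Psi}, we obtain
\[ \E\sum_{k=1}^n\one_{\Omega_k}\E_{k-1}\Psi(V_k)\ll\E\Psi(U_\kappa)\ll\E U_\kappa^p\le\|f\|_p^p . \]

It remains to show that $\E_{k-1}\min(1,(V_k^*)^r)\ll\E_{k-1}\Psi(V_k)$. Fix $x$ and put $h_v(\eta):=\sum_{c\ne c_v}f_c(x)\eta^{a(c)}$ and $h:=(h_v)$. Then $V_k(x+y)=\|h(\eta)\|$ and $V_k^*(x+y)=\|\mathcal Ch(\eta)\|$, where $\mathcal C$ acts on each coordinate. Write $h=h'+h''$ with $h':=h\one_{\{\|h\|\le1\}}$. We have
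\[ \min(1,\|\mathcal Ch\|^r)\ll\|\mathcal Ch'\|^r+\|\mathcal Ch''\|^p . \]
By Theorem~\ref{thm:CH} with $q=r$ and $q=p$, the integral of the right-hand side over $\K_{m_k}$ is $\ll\int(\|h'\|^r+\|h''\|^p)\le\int\Psi(\|h\|)$, as required.
\end{proof}

\subsection{Stopping times on the tree}

We attach a size $s_v$ to each vertex. For a leaf, we put $\delta_v^*=\rho_v=s_v:=0$. For $v$ of level $k\ge1$, we define
\[ \rho_v:=\E_{k-1}\Psi(\delta_v)+\max_c\rho_c,\qquad
s_v:=\max_c\max\big(\rho_v^{1/r},\,s_c,\,|f_c|,\,\delta_c^*\big), \]
where $c$ runs over the children of $v$. Thus $s_v$ is $\F_{k-1}$-measurable and does not decrease as we move towards the root.

Let $\Omega:=\Omega_{n+1}\cap\{Z<1\}$. By Doob's inequality and Lemma~\ref{lem:gain},
\begin{equation}\label{eq:bad}
\PP(G\setminus\Omega)\ll\|f\|_p^p .
\end{equation}
On $\Omega$, we have
\begin{equation}\label{eq:good}
\sum_{k=1}^n\E_{k-1}\Psi(V_k)+\sum_v(\delta_v^*)^r=Z<1 .
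\end{equation}
Since $|f_v|\le\E_k|f|$ at level $k$, it follows that $|f_v|$, $\delta_v^*$, and $s_v$ are all at most $1$ on $\Omega$.

For $0<\lambda<1$, let $\mathcal M_\lambda(x)$ be the set of minimal vertices $v$ with $s_v(x)>\lambda$. These are pairwise disjoint cosets. We denote their number by $N_\lambda(x)$.

\begin{lemma}\label{lem:count}
We have $\E\big(\one_\Omega N_\lambda^{p/r}\big)\ll\lambda^{-r}\|f\|_p^p$.
\end{lemma}

\begin{proof}
A vertex $v$ in $\mathcal M_\lambda$ has a child with $|f_c|>\lambda\ge s_c$, or it has a child with $\delta_c^*>\lambda$, or it satisfies $\rho_v>\lambda^r$. Let $N_1$, $N_2$, and $N_3$ be the numbers of vertices of these three kinds.

For a vertex $c$ of level $k$, the set $\Theta_c:=\{|f_c|>\lambda\ge s_c\}$ belongs to $\F_k$, so multiplication by $\one_{\Theta_c}$ commutes with $S_c$. Two distinct vertices are either disjoint or nested, and in the latter case their sets $\Theta_c$ are disjoint. Hence the operators $g\mapsto\one_{\Theta_c}S_cg$ are mutually orthogonal projections on $L^2$. The linear map $g\mapsto(\one_{\Theta_c}S_cg)_c$ is therefore a contraction from $L^2$ to $L^2(\ell^2)$. Since $|S_cg|\le\E_k|g|$, it has norm at most $q'$ from $L^q$ to $L^q(\ell^\infty)$ for $1<q<\infty$. As $r>\max(p,p')$, we may choose $q$ such that $1/p=1/r+(1-2/r)/q$. The Riesz--Thorin theorem for mixed norms \cite{BP} then shows that the map has norm $\ll1$ from $L^p$ to $L^p(\ell^r)$. Taking $g=f$, we get $\E N_1^{p/r}\ll\lambda^{-p}\|f\|_p^p$.

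By \eqref{eq:good}, we have $N_2^{p/r}\le N_2\le\lambda^{-r}Z$ on $\Omega$.

To estimate $N_3$, we note that any set $\mathcal S$ of at most $N$ vertices of level $k$ satisfies
\[ \sum_{w\in\mathcal S}\Psi(\delta_w)\ll N^{1-p/r}\Psi(V_k). \]
This is clear where $V_k\le1$, and elsewhere it follows from \eqref{eq:Psi} and H\"older's inequality. The inequality persists when $\E_{k-1}$ is applied to both sides. At a given point, each $\rho_v$ is a sum of terms $\E_{k-1}\Psi(\delta_w)$ along a path descending from $v$, and the paths from distinct vertices of $\mathcal M_\lambda$ are disjoint. Hence \eqref{eq:good} gives $N_3\lambda^r\ll N_3^{1-p/r}Z$ on $\Omega$. The result now follows from Lemma~\ref{lem:gain}.
\end{proof}

Let $\beta$ be in the spectrum of $f$, and let $\{\beta\}=v_0\subset v_1\subset\dots\subset v_n$ be the path from $\beta$ to the root. We let $t_k$ be the sum of $f_c$ over the children $c$ of $v_k$ that precede $v_{k-1}$. Then $t_k$ depends on $\beta$ only through $v_{k-1}$, and
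\begin{equation}\label{eq:path}
S_{W(\beta)}f=f_{v_0}+\sum_{k=1}^nt_k .
\end{equation}
The digits preceding a given digit form an interval, so that
\begin{equation}\label{eq:jump}
|t_k|\le s_{v_k}+\delta^*_{v_k}\quad(k\le n),\qquad\text{whence}\qquad|t_k|\le2s_{v_{k+1}}\quad(k<n).
\end{equation}
For a vertex $w$ of level $l$, we take any such path with $v_l=w$ and define
\[ R_{w,\lambda}:=\max\Big\{\Big|\sum_{l<k\le b}t_k\Big|:\ l\le b<n,\ s_{v_{b+1}}\le2\lambda\Big\}, \]
where the maximum of the empty set is $0$. This function does not depend on the chosen path.

\begin{lemma}\label{lem:tail}
There is a constant $C_1$, depending only on $p$, such that
\[ \PP\big(A\cap\{R_{w,\lambda}>jC_1\lambda\}\big)\le2^{-j}\PP(A) \]
whenever $w$ has level $l$, $A$ is in $\F_l$, $0<\lambda<1$, and $j=0,1,2,\dots$.
\end{lemma}

\begin{proof}
Fix $\beta$ with $v_l=w$, and consider the martingales
\[ X_k:=\overline{\chi_\beta}f_{v_k},\qquad Y_k:=\overline{\chi_\beta}(f_{v_0}+t_1+\dots+t_k)=S_{W(\beta)-\beta}X_k . \]
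Let $\tau$ be the largest $k\le n$ for which $s_{v_k}\le2\lambda$. Then $\{\tau\ge k\}$ is in $\F_{k-1}$, and $R_{w,\lambda}=\max_{l\le b<\tau}|Y_b-Y_l|$.

Suppose that $B$ is in $\F_i$ and that $\tau>i$ on $B$. On this set, $|X_i|\le2\lambda$ and $|X_\tau|\le2\lambda+\delta_{v_\tau}$. Moreover,
\[ \E\big(\one_B\Psi(\delta_{v_\tau})\big)\le\sum_{k>i}\E\big(\one_B\one_{\{\tau\ge k\}}\E_{k-1}\Psi(\delta_{v_k})\big)\le\E(\one_B\rho_{v_\tau})\le(2\lambda)^r\PP(B). \]
Since $t^p\le\lambda^p+\lambda^{p-r}\Psi(t)$, we obtain $\|\one_B(X_\tau-X_i)\|_p^p\ll\lambda^p\PP(B)$. The function $\one_B\one_{\{\tau\ge k\}}$ has its spectrum in $\Gamma_{k-1}$ when $k>i$. By \eqref{eq:W}, each nonzero coset of $\Gamma_{k-1}$ in $\Gamma_k$ lies either inside or outside $W(\beta)-\beta$. Considering one martingale difference at a time, we see that
\[ \one_B(Y_\tau-Y_i)=S_{W(\beta)-\beta}\big(\one_B(X_\tau-X_i)\big). \]
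Lemma~\ref{lem:seg} and Doob's inequality now give a constant $C_0$, depending only on $p$, such that
\begin{equation}\label{eq:half}
\PP\Big(B\cap\Big\{\max_{i\le b\le\tau}|Y_b-Y_i|>C_0\lambda\Big\}\Big)\le\frac12\PP(B).
\end{equation}

We iterate this as in the proof of the John--Nirenberg inequality. Put $C_1:=C_0+4$, and let $\sigma_j$ be the first $b$ with $l\le b<\tau$ and $|Y_b-Y_l|>jC_1\lambda$, or $\infty$ if there is none. The set $B:=A\cap\{\sigma_j=i\}$ belongs to $\F_i$, and on it $|Y_i-Y_l|\le jC_1\lambda+4\lambda$ by \eqref{eq:jump}. Hence \eqref{eq:half} shows that $\sigma_{j+1}$ is finite on at most half of $B$. Summing over $i$, we obtain the lemma by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
We will show that
\begin{equation}\label{eq:weak}
\PP(W^*f>16)\ll\|f\|_p^p
\end{equation}
for every trigonometric polynomial $f$ and every $1<p<\infty$. By homogeneity, this is a weak type inequality. If the supremum is restricted to finitely many $\beta$, it extends to $L^p$ by Lemma~\ref{lem:seg}. The Marcinkiewicz interpolation theorem and monotone convergence then give the theorem.

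Let $\lambda$ run over the numbers $2^{-j}$, $j\ge1$, and put $K_\lambda:=\lceil\lambda^{-r(r+1)/p}\rceil$. By Lemma~\ref{lem:count} and \eqref{eq:bad},
\begin{equation}\label{eq:N}
\PP\big(\Omega\cap\{N_\lambda>K_\lambda\}\big)\ll\lambda\|f\|_p^p\quad\text{and}\quad\PP(N_\lambda\ge1)\ll\lambda^{-r}\|f\|_p^p .
\end{equation}
We list all vertices in a fixed order with nondecreasing levels. Let $A_{w,\lambda}$ be the set where $w$ is among the first $K_\lambda$ members of $\mathcal M_\lambda$. This set belongs to $\F_l$ if $w$ has level $l$, and $\sum_w\PP(A_{w,\lambda})\le K_\lambda\PP(N_\lambda\ge1)$. Hence Lemma~\ref{lem:tail} yields
\[ \sum_w\PP\big(A_{w,\lambda}\cap\{R_{w,\lambda}>\sqrt\lambda\}\big)\ll2^{-1/(C_1\sqrt\lambda)}K_\lambda\lambda^{-r}\|f\|_p^p\ll\lambda\|f\|_p^p . \]
We sum over $\lambda$ and use \eqref{eq:bad} and \eqref{eq:N}. Outside a set of measure $\ll\|f\|_p^p$, every point $x$ then lies in $\Omega$ and satisfies
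\begin{equation}\label{eq:R}
R_{w,\lambda}(x)\le\sqrt\lambda\qquad\text{for all }\lambda\text{ and all }w\in\mathcal M_\lambda(x).
\end{equation}

Fix such a point. To estimate $W^*f(x)$, it suffices to bound \eqref{eq:path} for $\beta$ in the spectrum of $f$. We have $|f_{v_0}|+|t_n|\le3$. If $k<n$ and $s_{v_{k+1}}=0$, then $t_k=0$ by \eqref{eq:jump}. We group the other indices $k<n$ according to the value of $\lambda$ for which $\lambda<s_{v_{k+1}}\le2\lambda$.

Each nonempty group is an interval $[k_1,k_2]$, and its first two terms contribute at most $8\lambda$ by \eqref{eq:jump}. The vertex $v_{k_1+1}$ contains a member $w$ of $\mathcal M_\lambda(x)$, and the paths from $w$ and from $\beta$ to the root coincide from level $k_1+1$ on. The sum of $t_k$ over $k_1+2\le k\le k_2$, if nonempty, is therefore the difference of two of the sums defining $R_{w,\lambda}$. By \eqref{eq:R}, its modulus is at most $2\sqrt\lambda$. Altogether,
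\[ |S_{W(\beta)}f(x)|\le3+\sum_{j\ge1}\big(8\cdot2^{-j}+2\cdot2^{-j/2}\big)<16, \]
which proves \eqref{eq:weak}.
\end{proof}

\section{Partial sums over convex sets}\label{sec:convex}

The sets in Lemma~\ref{lem:sets} come from a recursion that gives no useful bound on their size, and one may wonder whether a classical method of summation could replace them. We show that no convex sets will do. The argument of \cite[Sect.~2]{KQSS} realizes the lattice points of a ball as a section of an orthant, and Dvoretzky's theorem allows us to replace the orthant by an arbitrary large convex set.

\begin{theorem}\label{thm:convex}
Let $p\ne2$ and $M>0$. There are integers $n$ and $L$ such that $S_{K\cap\Z^n}$ has norm greater than $M$ on $L^p(\T^n)$ for every bounded convex set $K$ in $\RR^n$ that contains $[-L,L]^n$.
\end{theorem}

\begin{proof}
Replacing $K$ by $K\cap(-K)$ at most squares the norm, so we may assume that $K$ is symmetric. We denote its gauge by $\|\cdot\|_K$ and the Euclidean norm by $|\cdot|$.

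Put $q:=\min(p,p')$, fix $d>q/(2-q)$, and let $B_R:=\{\alpha\in\Z^d:|\alpha|\le R\}$. The Dirichlet kernel of $B_R$ has $L^1$ norm at least $c(d)R^{(d-1)/2}$ by the theorem of Il'in and Babenko \cite[Thm.~2.4]{KQSS}. That of the circumscribed cube has $L^q$ norm $O(R^{d(1-1/q)})$. Hence the norms of $S_{B_R}$ on $L^q(\T^d)$ tend to infinity, and by duality so do those on $L^p(\T^d)$. We choose $R$ with $R^2\notin\Z$ and a trigonometric polynomial $f$ such that $\|S_{B_R}f\|_p>M\|f\|_p$. We then choose $0<\varepsilon<1$ such that no lattice point satisfies $(1-\varepsilon)R\le|\alpha|\le(1+\varepsilon)R$.

By Dvoretzky's theorem \cite{Dv}, if $n$ is large enough in terms of $d$ and $\varepsilon$, then there is a linear map $A:\RR^d\to\RR^n$ such that
\[ |x|\le R\|Ax\|_K\le(1+\varepsilon)|x| . \]
Thus $\|A\alpha\|_K\le1-\varepsilon^2$ for $\alpha$ in $B_R$, and $\|A\alpha\|_K\ge1+\varepsilon$ for all other lattice points. Rounding the entries of $A$ to integers, we obtain a map $A'$ with $\|Ax-A'x\|_K\le d|x|/L$. If $L$ is large enough in terms of $d$, $R$, $\varepsilon$, and $f$, then $A'$ is injective, and for $\alpha$ in the spectrum of $f$ we have $A'\alpha\in K$ exactly when $\alpha\in B_R$. The substitution
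\[ f(\zeta)=\sum_\alpha\hat f(\alpha)\zeta^\alpha\quad\longmapsto\quad g(\eta):=\sum_\alpha\hat f(\alpha)\eta^{A'\alpha} \]
is induced by a surjective homomorphism from $\T^n$ to $\T^d$, and so it preserves $L^p$ norms. It takes $S_{B_R}f$ to $S_{K\cap\Z^n}g$, and the theorem follows.
\end{proof}

Suppose that finite sets $E_k$ increase to the dual group of $\T^\infty$ and that each of them contains all lattice points of its convex hull. Restricting to functions of the first $n$ variables, we see from Theorem~\ref{thm:convex} that the norms of $S_{E_k}$ on $L^p(\T^\infty)$ tend to infinity when $p\ne2$. Consequently, in any ordering of the characters that is a Schauder basis for such a space, only finitely many initial segments are convex in this sense.

\end{document}
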